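\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\up}{\underline{p}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dlog}{dlog}

\title{Globally quasi-$F$-regular varieties are of Fano type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

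\begin{abstract}
We prove that every globally quasi-$F$-regular projective variety is of Fano type, and that every quasi-$F$-regular affine variety is of klt type. This extends the theorem of Schwede and Smith to Witt vectors, in all dimensions and all positive characteristics. The proof gives a criterion for quasi-$F$-regularity in terms of the function field. It also shows that feeble quasi-$F$-regularity coincides with quasi-$F$-regularity, and that quasi-$F^\infty$-split varieties have non-negative log discrepancies, with no hypothesis on the canonical divisor.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\emph{Quasi-$F$-splitting} is the weakening of $F$-splitting obtained by replacing the structure sheaf with its Witt vectors. It was introduced by Yobuko \cite{Yob}. Tanaka, Witaszek, and Yobuko \cite{TWY} defined its iterated version, \emph{quasi-$F^e$-splitting}, and the corresponding analogue of $F$-regularity, \emph{quasi-$F$-regularity}. The computations of Kawakami, Takamatsu, and Yoshikawa \cite{KTY1,KTY2} show how much is gained. All smooth del Pezzo surfaces and all rational double points are quasi-$F$-split, and so is a Fano threefold carrying a wild conic bundle structure.

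One would like to know whether these larger classes still satisfy the geometric constraints that make $F$-splitting useful. The basic such constraint is the theorem of Schwede and Smith \cite{SS}: a globally $F$-regular projective variety is of Fano type, and a strongly $F$-regular singularity is of klt type. For Witt vectors, the results known to us are local and impose a condition on the canonical divisor, as in the earlier theorem of Hara and Watanabe \cite{HW}. Quasi-$F$-regular $\Q$-Gorenstein singularities are klt \cite{KTTWYY}. Sato, Takagi, and Yoshikawa \cite[Theorem~A]{STY} proved that a numerically $\Q$-Gorenstein singularity which is quasi-$F^e$-split for every $e$ is numerically log canonical. Baudin \cite[Theorem~D]{Bau26} obtained log canonicity from a single $e$, under hypotheses on the index and on resolution of singularities.

The proof of Schwede and Smith rests on two facts: a splitting determines a divisor, and splittings can be composed. Neither is available for Witt vectors. In this paper we find substitutes for both and obtain the following results. Throughout, $X$ is a normal quasi-projective variety over a perfect field of characteristic $p>0$, and $\Delta$ is an effective $\Q$-divisor with $\lfloor\Delta\rfloor=0$. We do not assume that $K_X+\Delta$ is $\Q$-Cartier.

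\begin{description}
\item[Varieties of Fano type] \textup{}\\
If $(X,\Delta)$ is globally quasi-$F$-regular, then there is a $\Q$-divisor $\Delta'\geq\Delta$ such that $-(K_X+\Delta')$ is ample and $(X,\Delta')$ is klt. Moreover, $(X,\Delta')$ is again globally quasi-$F$-regular, with the same length of Witt vectors (Theorem~\ref{thm:main}). In particular, globally quasi-$F$-regular projective varieties are of Fano type, and quasi-$F$-regular affine varieties are of klt type (Corollary~\ref{cor:fano}).

\item[A criterion for quasi-$F$-regularity] \textup{}\\
The definition of global quasi-$F$-regularity involves all effective divisors and all powers of Frobenius. We give an explicit divisor $H$ such that it suffices to find one integer $e$ for which $(X,\Delta+2p^{-e}H)$ is quasi-$F^e$-split. This is also equivalent to the solvability of one equation in the Witt vectors of the function field (Theorem~\ref{thm:criterion}). It follows that feeble global quasi-$F$-regularity, where the length of the Witt vectors may depend on the divisor and on $e$, is the same as global quasi-$F$-regularity (Corollary~\ref{cor:feeble}).

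\item[Quasi-$F^e$-split pairs] \textup{}\\
If $(X,\Delta)$ is quasi-$F^e$-split, then there is a sub-klt pair $(X,B)$ with $-(K_X+B)$ ample and $B\geq\Delta-2p^{-e}H$ (Theorem~\ref{thm:approx}). Letting $e$ grow, we find that all log discrepancies of a quasi-$F^\infty$-split pair are non-negative (Corollary~\ref{cor:lc}). For varieties over a perfect field, this extends \cite[Theorem~A]{STY} to arbitrary canonical divisors. We also show that a smooth projective quasi-$F^\infty$-split variety carries klt boundaries whose classes converge to $-K_X$ (Corollary~\ref{cor:cy}).
\end{description}

We now outline the proof. A quasi-$F^e$-splitting of length $n$ is a rational de Rham--Witt form $\alpha$ of top degree. Fix a separating transcendence basis $x_1,\ldots,x_d$ of the function field and put $\theta_n=\dlog[x_1]\wedge\cdots\wedge\dlog[x_d]$. We show that $\alpha=C^{n-1}(a\theta_n)$, where $C$ is the Cartier operator and $a$ is a Witt vector of rational functions. Along every divisorial valuation, the normalized order of $a$ equals that of $\alpha$ up to an error which is bounded \emph{independently of $n$} (Theorem~\ref{thm:expansion}). The components of $a$ are then almost pluri-anticanonical sections, and raising them to $p$-th powers takes the place of composing splittings. These components define $n$ different divisors. We merge them into one by a Kronecker substitution carried out at a high power of Frobenius (Proposition~\ref{prop:merge}). Resolution of singularities and Bertini theorems are not used.

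Some ingredients have precedents. De Rham--Witt forms were used to study quasi-$F^e$-splittings in \cite{Bau25,Bau26}. The weight that we attach to a form is modeled on the Gauss norms of \cite{DLZ}, and in length one it is the logarithmic order underlying the K\"ahler seminorm of \cite{Tem}.

We do not prove that a quasi-$F^\infty$-split variety carries an exact log Calabi--Yau boundary, as an $F$-split variety does by \cite{SS}. For a variety that is only quasi-$F$-split, our method gives only the case $e=1$ of Theorem~\ref{thm:approx}.

\section{Preliminaries}

\subsection{Notation and terminologies}
We work over a perfect field $k$ of characteristic $p>0$.
\begin{itemize}
\item $X$ is a normal quasi-projective variety of dimension $d\geq1$ over $k$, and $\cK$ is its function field. The coefficient of a prime divisor $P$ in a $\Q$-divisor $D$ is written $D_P$. Ample $\Q$-divisors are understood to be $\Q$-Cartier.
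\item A \emph{pair} $(X,\Delta)$ consists of $X$ and an effective $\Q$-divisor $\Delta$ with $\lfloor\Delta\rfloor=0$.
\item A \emph{divisorial valuation} of $\cK$ is a valuation $v=\ord_E$, where $E$ is a prime divisor on a normal variety with function field $\cK$. Since $k$ is perfect, its valuation ring $\sO_v$ is a localization of a smooth $k$-algebra of dimension $d$.
\item Let $B$ be a $\Q$-divisor, not necessarily effective, such that $K_X+B$ is $\Q$-Cartier. For a divisorial valuation $v$ with a center on $X$, we write $A_{X,B}(v)$ for the log discrepancy. We call $(X,B)$ \emph{sub-lc} (resp.~\emph{sub-klt}) if these numbers are all non-negative (resp.~positive). We drop the prefix when $B$ is effective.
\item $X$ is \emph{of klt type} if $(X,\Delta)$ is klt for some $\Delta$. A projective $X$ is \emph{of Fano type} if $\Delta$ can moreover be chosen with $-(K_X+\Delta)$ ample.
\item The letters $\delta$ and $\varepsilon$ denote rational numbers.
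\end{itemize}

For an $\mathbb F_p$-algebra $S$, we denote by $[g]\in W_n(S)$ the Teichm\"uller lift of $g\in S$. We denote by $\sigma$ the endomorphism $(a_i)_i\mapsto(a_i^p)_i$ of $W_n(S)$, and reserve the letter $F$ for the Frobenius of the de Rham--Witt complex. We use the standard identity
\begin{equation}\label{eq:teich}
u^{p^{n-1}}=[u_0]^{p^{n-1}}\qquad\text{for }u=(u_0,\ldots,u_{n-1})\in W_n(S).
\end{equation}
For a divisorial valuation $v$ and $a=(a_0,\ldots,a_{n-1})\in W_n(\cK)$, we put
\[
v(a):=\min_i\,p^{-i}v(a_i).
\]
The Witt addition and multiplication polynomials are weighted homogeneous, so
\[
v(a+b)\geq\min\{v(a),v(b)\},\qquad v(ab)\geq v(a)+v(b),\qquad v(\sigma a)=p\,v(a),
\]
and $v([g]a)=v(g)+v(a)$. For a $\Q$-divisor $D$, the Witt divisorial sheaf $W_n\sO_X(D)$ of \cite{Tan} consists of the $a\in W_n(\cK)$ with $\ord_P(a)\geq-D_P$ for all prime divisors $P$ meeting the given open set.

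\subsection{De Rham--Witt forms of top degree}
We use the de Rham--Witt complex $W_n\Omega^\bullet$ of \cite{Ill}, with its restriction $R$, Frobenius $F$, and Verschiebung $V$. These satisfy
\[
FV=VF=p,\qquad FdV=d,\qquad V(a)\alpha=V(aF\alpha),\qquad F\dlog[g]=\dlog[g].
\]
We write $\up\colon W_{n-1}\Omega^\bullet\to W_n\Omega^\bullet$ for the map determined by $\up\circ R=p$.

\begin{thm}[Illusie, Ekedahl]\label{thm:known}
Let $S$ be a localization of a smooth $k$-algebra of pure dimension $d$.
\begin{itemize}
\item[\textup{(1)}] The following sequence is exact:
\[
0\to W_{n-1}\Omega^d_S\xrightarrow{\ \up\ }W_n\Omega^d_S\xrightarrow{F^{n-1}}\Omega^d_S\to0.
\]
\item[\textup{(2)}] The map $F\colon W_{n+1}\Omega^d_S\to W_n\Omega^d_S$ is surjective, and there is a unique additive endomorphism $C$ of $W_n\Omega^d_S$ with $C\circ F=R$.
\item[\textup{(3)}] The module $W_n\Omega^d_S$ is canonically isomorphic to the dualizing module $W_n\omega_S$, in such a way that $\up$ and $C$ are the trace maps of $R$ and $\sigma$. In particular, by duality for finite morphisms, the map
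\[
W_n\Omega^d_S\to\Hom_{W_n(S)}(\sigma^e_*W_n(S),W_n\Omega^d_S),\qquad\alpha\mapsto\bigl(a\mapsto C^e(a\alpha)\bigr)
\]
is bijective for every $e\geq0$.
\end{itemize}
\end{thm}

For (1) and (2), see \cite[I.3.4, I.3.11, I.3.21]{Ill}. For (3), see \cite[Theorem~4.1]{Eke} and \cite[Remark~2.2.2]{Bau25}.

\begin{lem}\label{lem:cartier}
Let $S$ be as in Theorem~\ref{thm:known}.
\begin{itemize}
\item[\textup{(1)}] The operator $C$ commutes with $R$, $F$, and $\up$. For $a\in W_n(S)$ and $\alpha\in W_n\Omega^d_S$, we have $C(\sigma(a)\alpha)=aC(\alpha)$ and $V\alpha=\up C\alpha$.
\item[\textup{(2)}] We have $C^n(d\beta)=0$ for every $\beta\in W_n\Omega^{d-1}_S$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\alpha=F\gamma$ and $a=R\widetilde a$. Then $RC\alpha=R^2\gamma=CR\alpha$ and $FC\alpha=FR\gamma=R\alpha=CF\alpha$. Since $C$ commutes with $R$ and $p$, it commutes with $\up$. Moreover,
\[
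C(\sigma(a)\alpha)=CF(\widetilde a\gamma)=aR\gamma=aC\alpha,\qquad V\alpha=p\gamma=\up R\gamma=\up C\alpha.
\]
This proves (1). For (2), we have $Cd\beta=CFdV\beta=d(RV\beta)$, and $(RV)^n=0$ on $W_n\Omega^{d-1}_S$.
\end{proof}

Let $v$ be a divisorial valuation. By Theorem~\ref{thm:known}(1) and induction on $n$, the map $W_n\Omega^d_{\sO_v}\to W_n\Omega^d_\cK$ is injective. We call the elements of its image \emph{regular at $v$}.

\begin{lem}\label{lem:regular}
Let $\alpha\in W_n\Omega^d_\cK$ and $e\geq0$. The following are equivalent.
\begin{itemize}
\item[\textup{(1)}] $\alpha$ is regular at $v$.
\item[\textup{(2)}] $\up\alpha$ is regular at $v$.
\item[\textup{(3)}] $C^e(a\alpha)$ is regular at $v$ for every $a\in W_n(\sO_v)$.
\end{itemize}
\end{lem}

\begin{proof}
Clearly (1) implies (2) and (3). Assume (2). The regular form $\up\alpha$ is killed by $F^n$, so it equals $\up\alpha'$ for a regular form $\alpha'$. Since $\up$ is injective, $\alpha=\alpha'$.

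Assume (3). By Theorem~\ref{thm:known}(3) for $\sO_v$, there is a regular form $\alpha'$ with $C^e(a\alpha)=C^e(a\alpha')$ for all $a\in W_n(\sO_v)$. We have $W_n(\cK)=W_n(\sO_v)[1/[t]]$ for a uniformizer $t$, so by Lemma~\ref{lem:cartier}(1) this equality holds for all $a\in W_n(\cK)$. Theorem~\ref{thm:known}(3) for $\cK$ gives $\alpha=\alpha'$.
\end{proof}

\begin{conv}\label{conv:theta}
We fix a separating transcendence basis $x_1,\ldots,x_d$ of $\cK/k$ and put
\[
\theta_n:=\dlog[x_1]\wedge\cdots\wedge\dlog[x_d]\in W_n\Omega^d_\cK,\qquad\theta:=\theta_1\neq0.
\]
Then $R\theta_{n+1}=F\theta_{n+1}=\theta_n$. Hence
\[
C\theta_n=\theta_n\qquad\text{and}\qquad p^{n-1}\theta_n=\up^{n-1}\theta\neq0.
\]
On $X$, and on every other normal model of $\cK$, we take the divisor of $\theta$ as the canonical divisor.
\end{conv}

\subsection{Quasi-\texorpdfstring{$F^e$}{Fe}-splitting and quasi-\texorpdfstring{$F$}{F}-regularity}
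In this subsection, we recall the definitions of \cite{TWY} and restate them in terms of forms.

Let $W_n\omega_X(-K_X)$ be the pushforward of $W_n\Omega^d\otimes W_n\sO(-K_X)$ from the smooth locus of $X$. Its sections over an open set $U$ are the forms $\alpha\in W_n\Omega^d_\cK$ such that $[t_P]^{-(K_X)_P}\alpha$ is regular at every prime divisor $P$ meeting $U$, where $t_P$ is a uniformizer at $P$. The natural inclusion $\sO_X=\omega_X(-K_X)\hookrightarrow W_n\omega_X(-K_X)$ sends $1$ to $p^{n-1}\theta_n$.

\begin{defn}[\cite{TWY}]\label{defn:split}
Let $(X,\Delta)$ be a pair and let $n,e\geq1$.
\begin{itemize}
\item[\textup{(1)}] $(X,\Delta)$ is \emph{$n$-quasi-$F^e$-split} if there is a $W_n\sO_X$-homomorphism
\[
\varphi\colon\sigma^e_*W_n\sO_X(p^e\Delta)\to W_n\omega_X(-K_X)\qquad\text{with }\varphi(1)=p^{n-1}\theta_n.
\]
It is \emph{quasi-$F^e$-split} if this holds for some $n$, and \emph{quasi-$F^\infty$-split} if it is quasi-$F^e$-split for every $e$.
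\item[\textup{(2)}] $(X,\Delta)$ is \emph{globally $n$-quasi-$F$-regular} if for every effective divisor $E$ there is an $\varepsilon>0$ such that $(X,\Delta+\varepsilon E)$ is $n$-quasi-$F^e$-split for every $e$. It is \emph{globally quasi-$F$-regular} if this holds for some $n$.
\item[\textup{(3)}] $(X,\Delta)$ is \emph{feebly globally quasi-$F$-regular} if for every effective divisor $E$ there is an $\varepsilon>0$ such that $(X,\Delta+\varepsilon E)$ is quasi-$F^\infty$-split.
\end{itemize}
We omit $\Delta$ when it is zero, and we omit the word ``globally'' when $X$ is affine.
\end{defn}

Condition (1) is the form of the definition in terms of splittings; see \cite[Proposition~3.19]{TWY}. By linearity over $W_n(\cK)$, the condition on $\varphi(1)$ says that $\varphi\circ\sigma^e$ is the composite $W_n\sO_X(\Delta)\to\sO_X\hookrightarrow W_n\omega_X(-K_X)$. For $e=1$ and $\Delta=0$, one recovers the $n$-quasi-$F$-splitting of \cite{Yob,KTY2}.

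\begin{lem}\label{lem:translation}
A pair $(X,\Delta)$ is $n$-quasi-$F^e$-split if and only if there is an $\alpha\in W_n\Omega^d_\cK$ such that
\begin{itemize}
\item[\textup{(i)}] $C^e\alpha=p^{n-1}\theta_n$, and
\item[\textup{(ii)}] for every prime divisor $P$ on $X$ and every $a\in W_n(\cK)$ with $\ord_P(a)\geq-p^e(K_X+\Delta)_P$, the form $a\alpha$ is regular at $P$.
\end{itemize}
In this case, $(X,\Delta_0)$ is $n$-quasi-$F^{e_0}$-split whenever $0\leq\Delta_0\leq\Delta$ and $1\leq e_0\leq e$.
\end{lem}

\begin{proof}
A homomorphism $\varphi$ as in Definition~\ref{defn:split} is determined by its generic stalk. By Theorem~\ref{thm:known}(3), this stalk is $b\mapsto C^e(b\alpha)$ for a unique $\alpha$, and the condition on $\varphi(1)$ is (i). Given $\alpha$, this map sends $W_n\sO_X(p^e\Delta)$ into $W_n\omega_X(-K_X)$ if and only if
\[
[t_P]^{-(K_X)_P}C^e(b\alpha)=C^e\bigl([t_P]^{-p^e(K_X)_P}b\alpha\bigr)
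\]
is regular at $P$ for all $P$ and all $b$ with $\ord_P(b)\geq-p^e\Delta_P$. These $b$ form a $W_n(\sO_{X,P})$-module, so by Lemma~\ref{lem:regular} this is equivalent to (ii). For the last assertion, replace $\alpha$ with $C^{e-e_0}\alpha$ and use Lemma~\ref{lem:cartier}(1).
\end{proof}

\section{A function field criterion for quasi-\texorpdfstring{$F$}{F}-regularity}

\subsection{Weights of forms}
In this subsection, we show that a form of top degree is controlled, along all divisorial valuations at once, by one Witt vector.

\begin{defn}
Let $v$ be a divisorial valuation. The \emph{weight} $w_v(\alpha)$ of $\alpha\in W_n\Omega^d_\cK$ is the supremum of the real numbers $r$ with the following property:
\begin{equation}\label{eq:weight}
a\alpha\text{ is regular at $v$ for every }a\in W_n(\cK)\text{ with }v(a)>-r.
\end{equation}
\end{defn}

Since the inequality in \eqref{eq:weight} is strict, \eqref{eq:weight} holds if and only if $w_v(\alpha)\geq r$. For $n=1$, we have $w_v(\alpha)=\ord_v(\alpha)+1$, where $\ord_v$ is the order of vanishing of a rational section of $\Omega^d_{\sO_v}$. In particular,
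\begin{equation}\label{eq:discrepancy}
A_{X,B}(v)=w_v(\theta)-v(K_X+B)
\end{equation}
whenever $K_X+B$ is $\Q$-Cartier and $v$ has a center on $X$.

\begin{lem}\label{lem:weight}
For $\alpha,\beta\in W_n\Omega^d_\cK$ and $a\in W_n(\cK)$, the following hold.
\begin{itemize}
\item[\textup{(1)}] $w_v(\alpha+\beta)\geq\min\{w_v(\alpha),w_v(\beta)\}$ and $w_v(a\alpha)\geq v(a)+w_v(\alpha)$.
\item[\textup{(2)}] $w_v(C\alpha)\geq p^{-1}w_v(\alpha)$.
\item[\textup{(3)}] $w_v(\up\alpha)=w_v(\alpha)$.
\item[\textup{(4)}] $w_v(F^{n-1}\alpha)\geq p^{n-1}w_v(\alpha)$.
\item[\textup{(5)}] $w_v(\theta_n)\geq0$.
\end{itemize}
\end{lem}

\begin{proof}
Assertion (1) follows from the definition, and (2) follows from $aC(\alpha)=C(\sigma(a)\alpha)$.

For (3), note that $b\cdot\up\alpha=\up(R(b)\alpha)$ for $b\in W_{n+1}(\cK)$, and that $R$ maps $\{b\mid v(b)>-r\}$ onto the corresponding subset of $W_n(\cK)$. We conclude by Lemma~\ref{lem:regular}.

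We prove (4). Put $\psi:=F^{n-1}\alpha$ and take a real number $r\leq w_v(\alpha)$. Let $g\in\cK$ satisfy $v(g)>-p^{n-1}r$. For every $u\in\sO_v$, the Witt vector $V^{n-1}[ug]$ has valuation greater than $-r$. Hence
\[
V^{n-1}[ug]\cdot\alpha=V^{n-1}(ug\psi)=\up^{n-1}C^{n-1}(ug\psi)
\]
is regular. By Lemma~\ref{lem:regular}, first $C^{n-1}(ug\psi)$ is regular for every $u$, and then $g\psi$ is regular. Thus $w_v(\psi)\geq p^{n-1}r$.

Finally, we prove (5). Let $t$ be a uniformizer of $\sO_v$. Writing each $x_i$ as a unit times a power of $t$, we obtain $\theta_n=\gamma+\dlog[t]\wedge\gamma'$, where $\gamma$ and $\gamma'$ come from $W_n\Omega^\bullet_{\sO_v}$. If $v(a)>0$, then $a=\sum_iV^i[tb_i]$ with $b_i\in\sO_v$. Since
\[
V^i[tb_i]\cdot\dlog[t]=V^i([b_i]\,d[t])
\]
comes from $W_n\Omega^1_{\sO_v}$, the form $a\theta_n$ is regular.
\end{proof}

\begin{thm}\label{thm:expansion}
For every $\alpha\in W_n\Omega^d_\cK$, there is an $a\in W_n(\cK)$ with $\alpha=C^{n-1}(a\theta_n)$ such that the following hold for every divisorial valuation $v$.
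\begin{itemize}
\item[\textup{(1)}] $w_v(\alpha)-2w_v(\theta)\leq p^{1-n}v(a)\leq w_v(\alpha)$.
\item[\textup{(2)}] If $x_1,\ldots,x_d\in\sO_v^\times$, $\ord_v(\theta)=0$, and $\alpha$ is regular at $v$, then $v(a)\geq0$.
\end{itemize}
\end{thm}

\begin{proof}
The upper bound in (1) follows from $\alpha=C^{n-1}(a\theta_n)$ and Lemma~\ref{lem:weight}(1), (2), and (5). Put $c_n:=1+p^{-1}+\cdots+p^{1-n}$. Since $c_n\leq2$ and $w_v(\theta)\geq0$, it suffices to construct an $a$ with $\alpha=C^{n-1}(a\theta_n)$ which satisfies (2) and
\begin{equation}\label{eq:induction}
p^{1-n}v(a)\geq w_v(\alpha)-c_nw_v(\theta)
\end{equation}
for all $v$. We use induction on $n$. For $n=1$, we take $a:=\alpha/\theta$.

Let $n\geq2$ and write $F^{n-1}\alpha=g\theta$ with $g\in\cK$. By Lemma~\ref{lem:weight}(4),
\begin{equation}\label{eq:top}
p^{1-n}v(g)\geq w_v(\alpha)-p^{1-n}w_v(\theta).
\end{equation}
Put $\beta:=C^{n-1}([g]\theta_n)$. Then
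\[
F^{n-1}\beta=C^{n-1}(g^{p^{n-1}}\theta)=g\theta,
\]
so $\alpha-\beta=\up\alpha'$ for some $\alpha'\in W_{n-1}\Omega^d_\cK$. Lemma~\ref{lem:weight} gives $w_v(\beta)\geq p^{1-n}v(g)$, and hence
\[
w_v(\alpha')=w_v(\alpha-\beta)\geq w_v(\alpha)-p^{1-n}w_v(\theta).
\]
By the induction hypothesis, $\alpha'=C^{n-2}(a'\theta_{n-1})$ for some $a'\in W_{n-1}(\cK)$ with
\begin{equation}\label{eq:rest}
p^{2-n}v(a')\geq w_v(\alpha')-c_{n-1}w_v(\theta)\geq w_v(\alpha)-c_nw_v(\theta).
\end{equation}
Let $a''\in W_n(\cK)$ be obtained from $a'$ by appending the component $0$. Then
\[
\up\alpha'=p\,C^{n-2}(a''\theta_n)=C^{n-1}(p\,\sigma(a'')\theta_n).
\]
Therefore $a:=[g]+p\,\sigma(a'')$ satisfies $\alpha=C^{n-1}(a\theta_n)$. It does not depend on $v$, and \eqref{eq:induction} follows from \eqref{eq:top} and \eqref{eq:rest}.

In the situation of (2), the form $\theta_n$ is regular and $g\in\sO_v$. Thus $\beta$ is regular, and so is $\alpha'$ by Lemma~\ref{lem:regular}. By induction $v(a')\geq0$, and hence $v(a)\geq0$.
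\end{proof}

\subsection{Admissible divisors}
In this subsection, we replace splittings with solutions of one equation in $W_n(\cK)$. Unlike a splitting, a solution can be moved to any higher power of Frobenius.

\begin{defn}\label{defn:admissible}
Let $B$ be a $\Q$-divisor on $X$, not necessarily effective. We say that $B$ is \emph{$n$-admissible} if there are $N\geq0$ and $a\in W_n(\cK)$ such that
\[
C^N(a\theta_n)=p^{n-1}\theta_n\qquad\text{and}\qquad\ord_P(a)\geq p^N(K_X+B)_P
\]
for every prime divisor $P$ on $X$. We call $(N,a)$ a \emph{solution} for $B$.
\end{defn}

If $(N,a)$ is a solution for $B$, then so is $(N+1,\sigma a)$. A solution for $B$ is also a solution for every $\Q$-divisor $B_0\leq B$.

\begin{conv}\label{conv:H}
Let $H$ be an effective ample Cartier divisor on $X$, and let $\Sigma$ be its support, regarded as a reduced divisor. We call $H$ a \emph{test divisor} if
\begin{itemize}
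\item $\Sigma$ contains the supports of $K_X,\Div(x_1),\ldots,\Div(x_d)$, and
\item $H\geq2(K_X+\Sigma)$.
\end{itemize}
A sufficiently large power of any ample line bundle has a non-zero section vanishing on a given finite set of prime divisors. The second condition is then achieved by raising this section to a power. Thus test divisors exist, and we may require $\Sigma$ to contain any given divisor. From now on, $H$ is a test divisor and $\Sigma$ is its support.
\end{conv}

\begin{prop}\label{prop:compare}
Let $(X,\Delta)$ be a pair.
\begin{itemize}
\item[\textup{(1)}] If $\Supp\Delta\subseteq\Sigma$ and $(X,\Delta)$ is $n$-quasi-$F^e$-split, then $\Delta-p^{-e}H$ is $n$-admissible.
\item[\textup{(2)}] If $\Delta+\delta H$ is $n$-admissible for some $\delta>0$, then $(X,\Delta)$ is $n$-quasi-$F^e$-split for every $e$.
\end{itemize}
\end{prop}

\begin{proof}
We first prove (1). Take $\alpha$ as in Lemma~\ref{lem:translation}, and write $\alpha=C^{n-1}(a\theta_n)$ as in Theorem~\ref{thm:expansion}. Put $N:=e+n-1$. Then $C^N(a\theta_n)=p^{n-1}\theta_n$. If $P\nsubseteq\Sigma$, then $\alpha$ is regular at $P$, and Theorem~\ref{thm:expansion}(2) gives $\ord_P(a)\geq0$. If $P\subseteq\Sigma$, then
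\[
w_P(\alpha)\geq p^e(K_X+\Delta)_P\qquad\text{and}\qquad2w_P(\theta)=2(K_X+\Sigma)_P\leq H_P.
\]
Hence Theorem~\ref{thm:expansion}(1) gives $\ord_P(a)\geq p^N(K_X+\Delta-p^{-e}H)_P$. Thus $(N,a)$ is a solution for $\Delta-p^{-e}H$.

Next, we prove (2). Take a solution $(N,a)$ for $\Delta+\delta H$ with $N\geq e$. It suffices to check that $\alpha:=a\theta_n$ satisfies condition (ii) of Lemma~\ref{lem:translation} with $N$ in place of $e$. Suppose that $\ord_P(b)\geq-p^N(K_X+\Delta)_P$. Then $\ord_P(ab)\geq p^N\delta H_P$. If $P\subseteq\Sigma$, this number is positive, so $ab\theta_n$ is regular at $P$ by Lemma~\ref{lem:weight}(5). If $P\nsubseteq\Sigma$, then $ab\in W_n(\sO_{X,P})$ and $\theta_n$ is regular at $P$.
\end{proof}

\begin{prop}\label{prop:sublc}
Let $(N,a)$ be a solution for $B$, and assume that $K_X+B$ is $\Q$-Cartier. Then every divisorial valuation $v$ with a center on $X$ satisfies
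\[
v(K_X+B)\leq p^{-N}v(a)\leq w_v(\theta).
\]
In particular, $(X,B)$ is sub-lc.
\end{prop}

\begin{proof}
For each non-zero component $a_i$ of $a$, the $\Q$-Cartier divisor $\Div(a_i)-p^{N+i}(K_X+B)$ is effective. This gives the first inequality. By Lemma~\ref{lem:weight},
\[
w_v(\theta)=w_v(\up^{n-1}\theta)=w_v(C^N(a\theta_n))\geq p^{-N}v(a).
\]
The last assertion follows from \eqref{eq:discrepancy}.
\end{proof}

For $m\in\Z^d$, we write $x^m:=x_1^{m_1}\cdots x_d^{m_d}$. The next lemma shows that high powers of $C$ extract constant terms.

\begin{lem}\label{lem:constant}
Let $m\in\Z^d\setminus\{0\}$ and $\lambda\in W_n(k)$. Then $C^M(\lambda[x^m]\theta_n)=0$ for all $M\gg0$.
\end{lem}

\begin{proof}
Since $\sigma$ is bijective on $W_n(k)$, we may assume that $\lambda=1$. Write $m=p^sm'$, where some entry $m'_i$ is prime to $p$. Then
\[
C^s([x^m]\theta_n)=[x^{m'}]\theta_n=\pm\frac1{m'_i}\,d\Bigl([x^{m'}]\bigwedge_{j\neq i}\dlog[x_j]\Bigr).
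\]
This form is killed by $C^n$ by Lemma~\ref{lem:cartier}(2).
\end{proof}

\begin{prop}\label{prop:perturb}
Let $B$ be $n$-admissible, let $E$ be an effective divisor, and let $\delta>0$. Then $B+\varepsilon E-\delta H$ is $n$-admissible for some $\varepsilon>0$.
\end{prop}

\begin{proof}
Let $E'$ be the sum of the prime components of $E$ that are not contained in $\Sigma$. Along each of them, the $x_i$ are units, and their residues are algebraically dependent over $k$ because the residue field has transcendence degree $d-1$. Hence there is a non-zero $f\in k[x_1^{\pm1},\ldots,x_d^{\pm1}]$ vanishing along $E'$. After dividing by its lexicographically smallest term, we may write
\[
f=1+\sum_{m>0}\lambda_mx^m,
\]
where $>$ is the lexicographic order. Since $f$ has no poles outside $\Sigma$, we have $\Div(f)\geq E'-cH$ for some integer $c>0$.

Put $q:=p^{n-1}$. By \eqref{eq:teich}, we have $[f]^q=(1+\sum_{m>0}[\lambda_m][x^m])^q$. Apart from $1$, every term in the expansion of the right-hand side has the form $\lambda[x^m]$ with $m>0$. By Lemma~\ref{lem:constant}, $C^M([f]^q\theta_n)=\theta_n$ for $M\gg0$. If $(N,a)$ is a solution for $B$, then
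\[
C^{N+M}(\sigma^M(a)[f]^q\theta_n)=C^N(a\theta_n)=p^{n-1}\theta_n.
\]
Thus $B+\rho(E'-cH)$ is $n$-admissible, where $\rho:=qp^{-N-M}$. Take $M$ so large that $\rho c\leq\delta/2$, and then take $\varepsilon>0$ with $\varepsilon E\leq\rho E'+(\delta/2)H$. We obtain $B+\varepsilon E-\delta H\leq B+\rho(E'-cH)$, as required.
\end{proof}

\subsection{The criterion}

\begin{thm}\label{thm:criterion}
Let $(X,\Delta)$ be a pair, $H$ a test divisor, and $n$ a positive integer. Consider the following conditions.
\begin{itemize}
\item[\textup{(1)}] $(X,\Delta)$ is globally $n$-quasi-$F$-regular.
\item[\textup{(2)}] For some $e$, $(X,\Delta+2p^{-e}H)$ is an $n$-quasi-$F^e$-split pair.
\item[\textup{(3)}] $\Delta+\delta H$ is $n$-admissible for some $\delta>0$.
\item[\textup{(4)}] For every effective divisor $E$, $\Delta+\varepsilon E$ is $n$-admissible for some $\varepsilon>0$.
\end{itemize}
Then $(3)\Rightarrow(4)\Rightarrow(1)\Rightarrow(2)$. If $\Supp\Delta\subseteq\Sigma$, then all four conditions are equivalent. In particular, \textup{(1)} and \textup{(4)} are equivalent for every pair.
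\end{thm}

\begin{proof}
The implication $(3)\Rightarrow(4)$ is Proposition~\ref{prop:perturb}.

Assume (4), and let $E$ be an effective divisor. For small $\varepsilon>0$, the divisor $\Delta+\varepsilon(E+H)$ is $n$-admissible and $\lfloor\Delta+\varepsilon E\rfloor=0$. By Proposition~\ref{prop:compare}(2), $(X,\Delta+\varepsilon E)$ is $n$-quasi-$F^e$-split for every $e$. This proves (1).

Assume (1), and take $\varepsilon$ as in Definition~\ref{defn:split}(2) for $E=H$. By Lemma~\ref{lem:translation}, (2) holds for every $e$ with $2p^{-e}\leq\varepsilon$.

Finally, assume (2) and $\Supp\Delta\subseteq\Sigma$. By Proposition~\ref{prop:compare}(1), the divisor $\Delta+p^{-e}H$ is $n$-admissible, which gives (3). The last assertion holds because (1) and (4) do not involve $H$.
\end{proof}

\begin{cor}\label{cor:feeble}
A pair is feebly globally quasi-$F$-regular if and only if it is globally quasi-$F$-regular.
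\end{cor}

\begin{proof}
Let $(X,\Delta)$ be feebly globally quasi-$F$-regular, and choose $H$ with $\Supp\Delta\subseteq\Sigma$. Take $\varepsilon>0$ such that $(X,\Delta+\varepsilon H)$ is quasi-$F^\infty$-split, and take $e$ with $2p^{-e}\leq\varepsilon$. Then condition (2) of Theorem~\ref{thm:criterion} holds for some $n$. The converse is clear.
\end{proof}

\section{Applications of the criterion}

\subsection{Construction of a boundary}
The components of a solution define several divisors, each of which is $\Q$-linearly equivalent to $-K_X$. In this subsection, we merge them into a single divisor, at the cost of an arbitrarily small multiple of $H$.

\begin{prop}\label{prop:merge}
Let $B$ be $n$-admissible and let $\delta>0$. Then there is a $\Q$-divisor $B'$ on $X$ such that
\begin{itemize}
\item[\textup{(1)}] $B'\geq B-3\delta H$,
\item[\textup{(2)}] $K_X+B'\sim_\Q-2\delta H$,
\item[\textup{(3)}] $B'+\delta H$ is $n$-admissible, and
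\item[\textup{(4)}] $(X,B')$ is sub-klt.
\end{itemize}
\end{prop}

\begin{proof}
Put $q:=p^{n-1}$, and let $(N,a)$ be a solution for $B$ with $a=(a_0,\ldots,a_{n-1})$. We have
\[
\sigma^{n-1}(a)=\sum_{i=0}^{n-1}p^i[h_i],\qquad\text{where }h_i:=a_i^{p^{n-1-i}}.
\]
After replacing $(N,a)$ with $(N+n-1,\sigma^{n-1}a)$, we may therefore assume that
\[
a=\sum_{i=0}^{n-1}p^i[h_i]\qquad\text{and}\qquad\ord_P(h_i)\geq p^N(K_X+B)_P
\]
for all $i$ and $P$.

Put $t:=x_1$ and $m_i:=(q+1)^i$. Fix an integer $c$ such that $-cH\leq\Div(t^{qm_i})\leq cH$ for $0\leq i\leq n-1$. For $M\geq0$, we define
\[
g:=\Bigl(\sum_{i=0}^{n-1}h_i^{p^M}t^{m_i}\Bigr)^q\in\cK,\qquad u:=\sum_{j=0}^{n-1}p^j[t]^{-qm_j}\in W_n(\cK).
\]
By \eqref{eq:teich}, we have $[g]=(\sum_i[h_i]^{p^M}[t]^{m_i})^q$. Hence
\[
[g]u=\sum_{j=0}^{n-1}\ \sum_{l_0+\cdots+l_{n-1}=q}p^j\binom{q}{l_0,\ldots,l_{n-1}}\,\sigma^M\Bigl(\prod_i[h_i]^{l_i}\Bigr)\,[t]^{\sum_il_im_i-qm_j}.
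\]
The exponents of $[t]$ form a finite set that does not depend on $M$. Since $0\leq l_i\leq q$, the uniqueness of expansions in base $q+1$ shows that an exponent vanishes exactly when $l_j=q$ and the other $l_i$ are zero. By Lemmas~\ref{lem:cartier}(1) and~\ref{lem:constant}, for $M\gg0$ we obtain
\[
C^M([g]u\theta_n)=\sum_{j=0}^{n-1}p^j[h_j]^q\,\theta_n=\sigma^{n-1}(a)\theta_n.
\]
With $N':=M+n-1+N$, it follows that
\begin{equation}\label{eq:merged}
C^{N'}([g]u\theta_n)=p^{n-1}\theta_n.
\end{equation}
In particular, $g\neq0$. By the choice of $c$, we have
\begin{equation}\label{eq:orders}
\Div(g)\geq p^{N'}(K_X+B)-cH\qquad\text{and}\qquad\ord_P(u)\geq-cH_P
\end{equation}
for all $P$.

Take $M$ so large that also $cp^{-N'}\leq\delta$, and define
\[
B':=p^{-N'}\Div(g)-K_X-2\delta H.
\]
Then (2) holds by definition, and (1) follows from the first inequality in \eqref{eq:orders}. The second inequality gives
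\[
\ord_P([g]u)\geq\ord_P(g)-cH_P\geq p^{N'}(K_X+B'+\delta H)_P.
\]
Together with \eqref{eq:merged}, this shows that $(N',[g]u)$ is a solution for $B'+\delta H$, which proves (3).

Finally, we prove (4). Let $v$ be a divisorial valuation with a center on $X$. Since $X$ is quasi-projective, there is an effective Cartier divisor $E$ with $v(E)>0$. By (3) and Proposition~\ref{prop:perturb}, the divisor $B'+\varepsilon E$ is $n$-admissible for some $\varepsilon>0$. By Proposition~\ref{prop:sublc}, $(X,B'+\varepsilon E)$ is sub-lc. Therefore $A_{X,B'}(v)\geq\varepsilon v(E)>0$.
\end{proof}

\subsection{Varieties of Fano type}

\begin{thm}\label{thm:main}
Let $X$ be a normal quasi-projective variety over a perfect field of characteristic $p>0$, and let $L$ be an ample Cartier divisor on $X$. Let $(X,\Delta)$ be a globally $n$-quasi-$F$-regular pair. Then there is a $\Q$-divisor $\Delta'\geq\Delta$ such that
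\begin{itemize}
\item[\textup{(1)}] $-(K_X+\Delta')\sim_\Q\eta L$ for some rational number $\eta>0$,
\item[\textup{(2)}] $(X,\Delta')$ is klt, and
\item[\textup{(3)}] $(X,\Delta')$ is globally $n$-quasi-$F$-regular.
\end{itemize}
If $(X,\Delta)$ is only assumed to be feebly globally quasi-$F$-regular, then the same conclusion holds for some $n$.
\end{thm}

\begin{proof}
By Corollary~\ref{cor:feeble}, it suffices to prove the first assertion. Choose a test divisor $H$ that is linearly equivalent to a positive multiple of $L$ and satisfies $\Supp\Delta\subseteq\Sigma$. By Theorem~\ref{thm:criterion}, the divisor $B:=\Delta+3\delta H$ is $n$-admissible for some $\delta>0$. Let $\Delta':=B'$ be the divisor given by Proposition~\ref{prop:merge}. Then $\Delta'\geq\Delta\geq0$, and (1) and (2) hold. In particular, $\lfloor\Delta'\rfloor=0$. Since $\Delta'+\delta H$ is $n$-admissible, assertion (3) follows from the implication $(3)\Rightarrow(1)$ of Theorem~\ref{thm:criterion}, which requires no condition on the support of $\Delta'$.
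\end{proof}

\begin{cor}\label{cor:fano}
Let $X$ be a normal variety over a perfect field of positive characteristic.
\begin{itemize}
\item[\textup{(1)}] If $X$ is projective and globally quasi-$F$-regular, then $X$ is of Fano type. In particular, $-K_X$ is big.
\item[\textup{(2)}] If $X$ is affine, then $X$ is quasi-$F$-regular if and only if there is a quasi-$F$-regular pair $(X,\Delta)$ with $K_X+\Delta\sim_\Q0$. In this case, $X$ is of klt type.
\end{itemize}
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to $(X,0)$, taking $L=0$ in the affine case. The remaining implication in (2) follows from the last assertion of Lemma~\ref{lem:translation}.
\end{proof}

\begin{rmk}
Corollary~\ref{cor:fano} covers varieties to which \cite{SS} does not apply. For instance, every two-dimensional klt singularity is quasi-$F$-regular \cite{KTTWYY}, while the quasi-$F$-split heights of rational double points in characteristic two are unbounded \cite[Table~1]{KTY2}. The converse of Corollary~\ref{cor:fano}(1) is false. For $p\geq3$, the Fermat hypersurface of degree $p+1$ in $\mathbb P^{p+1}$ is a smooth Fano variety that is not quasi-$F$-split \cite{KTY2}.
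\end{rmk}

\subsection{Quasi-\texorpdfstring{$F^e$}{Fe}-split pairs}
In this subsection, we drop the regularity assumption. The divisor that we construct may then have a negative part. The size of this part is bounded in terms of $e$ and $H$ alone, whatever the length of the Witt vectors.

\begin{thm}\label{thm:approx}
Let $H$ be a test divisor, and let $(X,\Delta)$ be a quasi-$F^e$-split pair with $\Supp\Delta\subseteq\Sigma$. Then there is a $\Q$-divisor $B$ such that $(X,B)$ is sub-klt,
\[
B\geq\Delta-\frac{2}{p^e}H,\qquad\text{and}\qquad K_X+B\sim_\Q-\frac{2}{3p^e}H.
\]
\end{thm}

\begin{proof}
By Proposition~\ref{prop:compare}(1), the divisor $\Delta-p^{-e}H$ is $n$-admissible for some $n$. Apply Proposition~\ref{prop:merge} to it with $\delta:=p^{-e}/3$.
\end{proof}

Let $\Delta$ be any effective $\Q$-divisor, and let $v$ be a divisorial valuation with a center on $X$. In the spirit of de Fernex and Hacon \cite{dFH}, we define the log discrepancy by
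\[
A_{X,\Delta}(v):=\sup\{A_{X,\Gamma}(v)\mid\Gamma\geq\Delta\text{ and }K_X+\Gamma\text{ is $\Q$-Cartier}\}.
\]
If $K_X+\Delta$ is $\Q$-Cartier, this is the usual log discrepancy.

\begin{cor}\label{cor:lc}
Let $\Delta$ be a $\Q$-divisor on $X$ with coefficients in $[0,1]$. Assume that $(X,(1-p^{-e})\Delta)$ is quasi-$F^e$-split for every $e$, as is the case if $(X,\Delta)$ is a quasi-$F^\infty$-split pair. Then
\[
A_{X,\Delta}(v)\geq0
\]
for every divisorial valuation $v$ with a center on $X$.
\end{cor}

\begin{proof}
Choose $H$ with $\Supp\Delta\subseteq\Sigma$, so that $\Delta\leq H$. For every $e$, Theorem~\ref{thm:approx} gives a $\Q$-divisor $B_e\geq\Delta-3p^{-e}H$ such that $(X,B_e)$ is sub-klt. Taking $\Gamma=B_e+3p^{-e}H$, we obtain $A_{X,\Delta}(v)\geq-3p^{-e}v(H)$. Now let $e$ tend to infinity.
\end{proof}

\begin{rmk}
Suppose that $K_X+\Delta$ is numerically $\Q$-Cartier in the sense of \cite{STY}. For $\Gamma$ as in the definition of $A_{X,\Delta}(v)$, the numerical pullback of $\Gamma-\Delta$ is effective by the negativity lemma. Hence $A_{X,\Delta}(v)$ is at most the numerical log discrepancy. Corollary~\ref{cor:lc} therefore recovers \cite[Theorem~A]{STY} for varieties over a perfect field. The theorem in \cite{STY} also allows $F$-finite normal domains that are not of finite type.
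\end{rmk}

Theorem~\ref{thm:approx} also has content for smooth varieties, where the local statement is trivial.

\begin{cor}\label{cor:cy}
Let $X$ be a smooth projective quasi-$F^\infty$-split variety. Then there are effective $\Q$-divisors $\Gamma_e$, for $e\gg0$, such that $(X,\Gamma_e)$ is klt and the numerical classes of $K_X+\Gamma_e$ converge to zero.
\end{cor}

\begin{proof}
Since $X$ is smooth, $(X,cH)$ is klt for some rational number $c>0$. Let $B_e$ be given by Theorem~\ref{thm:approx} with $\Delta=0$. Put $s_e:=2/(cp^e)$, which lies in $(0,1)$ for $e\gg0$, and define
\[
\Gamma_e:=(1-s_e)B_e+s_ecH.
\]
This divisor is effective because $B_e\geq-2p^{-e}H$. The pair $(X,\Gamma_e)$ is klt because its log discrepancies are convex combinations of those of $(X,B_e)$ and $(X,cH)$. Finally,
\[
K_X+\Gamma_e\sim_\Q-\frac{2(1-s_e)}{3p^e}H+s_e(K_X+cH),
\]
and the right-hand side tends to zero.
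\end{proof}

\end{document}
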